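\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\IC}{{\mathbb C}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\kk}{{\mathcal K}}
\newcommand{\km}{{\mathcal M}}
\newcommand{\kr}{{\mathcal R}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fj}{{\mathfrak j}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pr}{\operatorname{pr}}

\title{Integral Mirror Maps and Symmetric Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

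\begin{document}

\begin{abstract}
The mirror map of the quartic K3 surface has integer coefficients, exists on the whole complexified K\"ahler cone, and is modular. We show, for any number of parameters, that under a growth condition the first two properties force the third. We consider linear differential systems with semisimple Galois group whose mirror map is given by quotients of integer series of polynomial growth. No geometric origin is assumed.
\\
- Such a mirror map satisfies modular equations for all rational translations.
\\
- If its natural domain is the tube over a convex cone without lines, then the cone is homogeneous and self-dual, and the mirror map is automorphic for an arithmetic group.
\\
- If it comes from a Calabi--Yau family with simple monodromy group, then the base of the family dominates a Shimura variety of the same dimension.
\end{abstract}

\maketitle
\tableofcontents

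\section{Introduction}

Near a point of large complex structure, a family of Calabi--Yau manifolds with $n$ parameters has a holomorphic period $\varpi_0$ and logarithmic periods $\varpi_1,\dots,\varpi_n$. Mirror symmetry interprets $\tau_j=\varpi_j/\varpi_0$ as coordinates on the complexified K\"ahler cone of the mirror. The \emph{mirror map} expresses the algebraic parameters of the family as series in $q_j=e^{2\pi i\tau_j}$.

For K3 surfaces this correspondence is global \cite{AM,Dolgachev}. Hartmann \cite{Hartmann} worked it out for the quartic. There $\tau$ is a Schwarz triangle function with angles $(0,\pi/2,\pi/4)$, and its inverse
\[ w=q-104\,q^2+6444\,q^3-\dots \]
is a modular function on the upper half plane. Lian and Yau \cite{LY} had observed the integrality of this series and its relation to moonshine. For lattice polarized K3 surfaces with more parameters, the half plane is replaced by the tube over a light cone, and the triangle group by an arithmetic orthogonal group.

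In these examples the shape of the cone and the arithmetic group are supplied by Hodge theory. We show that the integrality of the mirror map forces both.

We work with \emph{mirror systems} (Definition \ref{def:system}). These are integrable linear differential systems on a variety $X$ of dimension $n$, with solutions $\varpi_0,\dots,\varpi_n$ as above and with semisimple connected Galois group. Picard--Fuchs systems at points of large complex structure are examples. A function of $q$ is \emph{moderate} if it is a quotient of two series in $\IZ[[q_1,\dots,q_n]]$ with polynomially bounded coefficients. A \emph{moderate mirror map} is a transcendence basis $f=(f_1,\dots,f_n)$ of $\IC(X)$ whose $q$-expansions are moderate.

\begin{thm}[Theorem \ref{thm:symmetric}, Theorem \ref{thm:arithmetic}]\label{Mainthm}
Let $f$ be a moderate mirror map of a mirror system. Let $C\subset\IR^n$ be an open convex cone which contains the positive orthant and contains no line. Suppose that $f(\tau)$ extends meromorphically to $T=\IR^n+iC$, and across no point of $\partial T$. Then:
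\begin{enumerate}
\item[i)] $T$ is a Hermitian symmetric domain;
\item[ii)] $\Gamma=\{g\in\Aut(T)\mid f\circ g=f\}$ is an arithmetic lattice in $\Aut(T)$.
\end{enumerate}
\end{thm}

By the classification of symmetric tube domains \cite{FK}, the cone $C$ is then a product of half lines, light cones, cones of positive Hermitian matrices over $\IR$, $\IC$ or the quaternions, and copies of the exceptional cone of dimension $27$. The rank of the system is arbitrary. We do not assume that its monodromy is discrete or real, or that it carries a Hodge structure.

The main ingredient needs no hypothesis on the boundary.

\begin{thm}[Theorem \ref{thm:modeq}, Theorem \ref{thm:birational}]\label{Secondthm}
Let $f$ be a moderate mirror map of a mirror system.
\begin{enumerate}
\item[i)] For every $r\in\IQ^n$, the functions $f_j(\tau+r)$ are algebraic over $\IC(f_1(\tau),\dots,f_n(\tau))$.
\item[ii)] A subgroup of finite index in the monodromy group acts on $\tau$ by birational transformations of $\IC^n$.
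\end{enumerate}
\end{thm}

For a Calabi--Yau family with simple monodromy group, this already implies that the period map dominates a Shimura variety (Corollary \ref{cor:hodge}).

The proof has three steps. First, a root of unity of $p$-power order is $p$-adically close to $1$, so $f(\tau+r)$ is a rapidly convergent $p$-adic combination of derivatives of $f$. A determinant argument turns this into an algebraic relation. Second, we use the Galois group of the system to remove the derivatives from the relation. Third, we show that $\Gamma$ is a lattice, and that only a symmetric tube can carry one.

Earlier results on modularity of mirror maps start from geometry or from a special class of equations. Doran \cite{Doran} characterized the elliptic and K3 pencils with modular mirror map. Movasati and Shokri \cite{MS} studied integrality for triangle groups. Friedman and Laza \cite{FL} proved that semi-algebraic period images with quasi-projective quotient are Hermitian symmetric. The closest arithmetic result is the theorem of Calegari, Dimitrov and Tang \cite{CDT}, that a modular form with integer coefficients for a finite index subgroup of $SL_2(\IZ)$ is a congruence form. There the arithmetic group and the domain are given in advance.

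Our first step belongs to the tradition of arithmetic algebraization theorems \cite{Bost,CDT}. Approximating twists by polynomials in $q\,d/dq$ is familiar from $p$-adic modular forms \cite{Serre}, and the use of a multiplicity estimate at $q=0$ follows Nesterenko \cite{Nesterenko}. The second step uses Ax's method of invariant differential forms \cite{Ax}, applied to a connection form as in \cite{BCFN}. In the third step, the unimodularity argument goes back to Vey's work on compact quotients \cite{Vey}.

\section{Periods and mirror maps}

\subsection{Mirror systems}
Let $\bar X$ be a smooth irreducible complex affine variety of dimension $n$. Let $z_1,\dots,z_n$ be \'etale coordinates on $\bar X$ vanishing at a point $o$, and put $X=\bar X\setminus\{z_1\cdots z_n=0\}$. Consider an integrable system
\begin{equation}\label{eq:system}
 dY=YA,\qquad A=\sum_j A_j\,\frac{dz_j}{z_j},
\end{equation}
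where the $A_j$ are square matrices of regular functions on $\bar X$ and the $A_j(o)$ are nilpotent. Near $o$ there is a fundamental solution
\begin{equation}\label{eq:frobenius}
 Y=\exp\Big(\sum_j A_j(o)\log z_j\Big)\Psi,\qquad \Psi(o)=1,
\end{equation}
with $\Psi$ holomorphic. By \emph{periods} we mean linear combinations of the entries of the first column of $Y$.

\begin{defn}\label{def:system}
A \emph{mirror system} is a system \eqref{eq:system} together with periods $\varpi_0,\dots,\varpi_n$ such that
\begin{enumerate}
\item[i)] $\varpi_0$ and all $2\pi i\,\varpi_j-\varpi_0\log z_j$ are holomorphic at $o$, and $\varpi_0(o)\ne0$;
\item[ii)] the identity component $G^\circ$ of the differential Galois group $G$ is semisimple.
\end{enumerate}
\end{defn}

Condition ii) holds for the Gau\ss--Manin system of every smooth projective family, by Deligne's regularity and semisimplicity theorems \cite{Deligne70,Deligne71}.

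\subsection{The mirror map}
Put $\tau_j=\varpi_j/\varpi_0$ and $q_j=e^{2\pi i\tau_j}$. Then $q_j/z_j$ is a unit at $o$, so the $q_j$ are local coordinates. We write
\[ \partial_j=\partial/\partial\tau_j,\qquad \theta_j=q_j\,\partial/\partial q_j=(2\pi i)^{-1}\partial_j . \]
Let $\kk$ be the field of meromorphic germs at $q=0$. It contains $\IC(X)$. We also regard its elements as periodic functions on $U=\{\tau\mid \operatorname{Im}\tau_j>c\ \text{for all } j\}$, with $c$ large.

Let $\kr$ be the ring of series $\sum a_m q^m\in\IZ[[q_1,\dots,q_n]]$ such that $|a_m|$ is bounded by a polynomial in $|m|$. Its fraction field $\km\subset\kk$ is the field of moderate functions. Both are stable under the $\theta_j$.

\begin{lem}\label{lem:trajectory}
Let $\gamma(q)$ be the vector formed by affine coordinates of $\bar X$ and the entries of $\Psi$. Then $\theta_j\gamma=R_j(\gamma)$, where the $R_j$ are rational maps which are regular at $\gamma(0)$.
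\end{lem}

\begin{proof}
The corresponding statement holds for $z_j\,\partial/\partial z_j$, since $z_j\,\partial\Psi/\partial z_j=\Psi A_j-A_j(o)\Psi$. Comparing the terms without logarithms in \eqref{eq:frobenius}, we see that $\varpi_0$ and $\varpi_0\log(q_k/z_k)$ are linear forms in the entries of $\Psi$. So the matrix $(z_j\,\partial\log q_k/\partial z_j)$ is rational in $\gamma$, regular at $\gamma(0)$, and equal to the identity there. Its inverse expresses the $\theta_j$ through the $z_j\,\partial/\partial z_j$.
\end{proof}

\subsection{The Galois bundle}\label{sec:bundle}
We recall some Picard--Vessiot theory \cite[Ch.~1 and App.~D]{PS}. Let $x(\tau)\in X$ be the point with coordinates $q$. Let $P$ be the Zariski closure in $X\times GL$ of the image of
\[ s:U\to X\times GL,\qquad s(\tau)=(x(\tau),Y(\tau)). \]
Then $P$ is irreducible. It is a principal bundle over $X$ for the group $G$, which acts on $Y$ from the left. Its function field is the Picard--Vessiot field, and $s$ identifies it with a subfield of $\kk(\tau)$.

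Thus the $\tau_j$ are rational functions on $P$, and the $\partial_j$ are commuting rational vector fields. Each $\xi\in\fg=\operatorname{Lie}G$ defines a vertical vector field, which commutes with the horizontal lifts of vector fields on $X$.

The connection form
\[ \omega=dY\cdot Y^{-1}-YAY^{-1} \]
on $P$ takes values in $\fg$. If a point of $P$ is written locally as $g\cdot s(t)$, then $\omega=dg\cdot g^{-1}$. Hence
\begin{equation}\label{eq:MC}
 \omega(\partial_j)=0,\qquad \omega(\xi)=\xi,\qquad d\omega=\omega\wedge\omega .
\end{equation}
The components of $\omega$ and the $d\tau_j$ form a basis of the rational one-forms on $P$.

\subsection{Examples}

\begin{ex}
The mirror family of the quartic has the hypergeometric system with parameters $(\frac14,\frac12,\frac34;1,1)$ \cite{Hartmann}, and $G^\circ=SO_3$. Its mirror map
\[ w=\frac{\eta(\tau)^8\eta(2\tau)^8}{\big(2E_2(2\tau)-E_2(\tau)\big)^4} \]
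is a quotient of holomorphic modular forms with integer coefficients. So it is moderate, and Theorem \ref{Mainthm} applies with $C=\IR_{>0}$.
\end{ex}

\begin{ex}
Take a smooth toroidal chart at a deepest cusp of a moduli space of principally polarized abelian $g$-folds with level structure. The periods of the holomorphic $g$-form define a mirror system with $n=g(g+1)/2$. Quotients of Siegel modular forms with integer Fourier coefficients give a moderate mirror map. Here $C$ is the cone of positive definite real symmetric matrices.
\end{ex}

\section{Twists by roots of unity}

From now on we fix a mirror system with a moderate mirror map $f$. Let $K\subset\kk$ be the field generated over $\IC$ by the $f_j$ and all their derivatives with respect to $\theta_1,\dots,\theta_n$. By Lemma \ref{lem:trajectory} it lies in $\IC(\gamma)$, so it is finitely generated. In this section we show that $f(\tau+r)$ is algebraic over $K$.

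\subsection{A multiplicity estimate}
We use two known results about polynomials on $\IC^k$.
\begin{itemize}
\item (Gabrielov \cite{Gabrielov}) Let $v$ be a polynomial vector field. There is a constant $B$ such that, at any point where $v\neq0$, a polynomial of degree at most $D$, $D\ge2$, either vanishes identically on the trajectory or vanishes on it to order at most $D^B$.
\item (Ji--Koll\'ar--Shiffman \cite{JKS}) Let $F_1,\dots,F_l$ have degree at most $e$ and nonempty common zero set $Z$. On every bounded set there is an inequality $\operatorname{dist}(y,Z)^\nu\le c\max_j|F_j(y)|$ with $\nu\le(2e)^k$.
\end{itemize}

\begin{prop}\label{prop:zero}
Let $\gamma:(\IC^n,0)\to\IC^m$ be a holomorphic germ with $(\theta_1+\dots+\theta_n)\gamma=R(\gamma)$, where $R$ is rational and regular at $\gamma(0)$. There is a constant $B$ such that
\[ \ord_0F(\gamma)\le D^B \]
for all $D\ge 2$ and all polynomials $F$ of degree at most $D$ with $F(\gamma)\not\equiv0$.
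\end{prop}

\begin{proof}
Write $R=R_0/h$ with $R_0,h$ polynomial and $h(\gamma(0))\ne0$. Fix a ball around $\gamma(0)$ on which $h\ne0$ and $R$ has a Lipschitz constant $\kappa$. Consider the polynomial vector field
\[ v=h(y)\,t\,\partial_t+R_0(y)\cdot\partial_y \quad\text{on }\IC\times\IC^m . \]
Given $F$, let $\mu=\ord_0F(\gamma)$. We may assume $\mu>0$. Choose a unit vector $b$ such that $F(\gamma(tb))$ has order $\mu$ in $t$. The curve $\beta(t)=(t,\gamma(tb))$ is tangent to $v$.

Let $Z$ be the common zero set of $F,vF,\dots,v^lF$, where $l$ is Gabrielov's bound. Then $F$ vanishes on the whole trajectory through any point of $Z$ at which $th\ne0$. Along $\beta$ the field $v$ acts as a unit times $t\,d/dt$, so each $v^jF$ is $O(t^\mu)$ on $\beta$. Therefore
\[ \operatorname{dist}(\beta(t),Z)^\nu=O(t^\mu), \]
where $\nu$ is bounded by a fixed power of $D$. It suffices to show that $\operatorname{dist}(\beta(t),Z)\ge t^{\kappa+2}$ for small $t>0$, since then $\mu\le(\kappa+2)\nu$.

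Suppose this fails for a sequence $t\to0$. We obtain points $(t',y')\in Z$ with $t'/t\to1$ and $|y'-\gamma(t'b)|=O(t^{\kappa+2})$. Follow the solution of $t\,dy/dt=R(y)$ through $(t',y')$ radially outwards, up to a small fixed radius $t_0$. By Gronwall's lemma in the variable $\log|t|$, its distance from $\gamma(tb)$ grows at most by the factor $(t_0/|t'|)^{\kappa}$. So these solutions converge to $\gamma(tb)$ on $(0,t_0]$. As $F$ vanishes on all of them, $F(\gamma(tb))\equiv0$. This is a contradiction.
\end{proof}

\subsection{The determinant argument}

\begin{thm}\label{thm:twist}
For every $r\in\IQ^n$, the translation $\tau\mapsto\tau+r$ preserves the algebraic closure of $K$ in $\kk$.
\end{thm}

\begin{proof}
Every such translation is a composition of substitutions which multiply a single $q_j$ by a root of unity of prime power order. So it suffices to treat $\sigma:q_1\mapsto\zeta q_1$, where $\zeta\neq1$ has $p$-power order. Put $\lambda=\zeta-1$, so that $\IZ[\zeta]/\lambda=\mathbb F_p$. Let $\kr_{(p)}\subset\km$ be the ring of fractions $a/b$ with $a,b\in\kr$ and $b\not\equiv0\bmod p$.

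The fields $\IC$ and $\km$ are linearly disjoint over $\IQ$. Hence we can choose generators $u_1,\dots,u_s\in\km$ of $K$ such that $\IQ[u_1,\dots,u_s]$ is stable under $\theta_1$: take sufficiently many derivatives of $f$, and adjoin the inverse of a common denominator. After multiplying by powers of $p$, we have $u_j=a_j/b$ with $a_j,b\in\kr$ and $b\not\equiv 0\bmod p$. Number them so that $u_1,\dots,u_d$ is a transcendence basis of $K$.

Let $V_e$ be the $\IQ$-span of the monomials of degree at most $e$ in $u_1,\dots,u_s$. There is a constant $c$ with
\[ \theta_1V_e\subset V_{e+c},\qquad \dim V_e=O(e^d). \]

Suppose that $\sigma u$ is transcendental over $K$, where $u$ is one of the $u_j$. For a large integer $D$, consider the $N=D^{d+1}$ series
\begin{equation}\label{eq:rows}
 b^{dD}(\sigma b)^D\,u_1^{e_1}\cdots u_d^{e_d}\,(\sigma u)^{e_0}\in\IZ[\zeta][[q]],\qquad 0\le e_j<D .
\end{equation}
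They are linearly independent over $\IC$.

{\em Step 1. A nonzero determinant.}
Apply Proposition \ref{prop:zero} to the germ $(\gamma,\sigma\gamma)$, with $\gamma$ as in Lemma \ref{lem:trajectory}. The $u_j$ and $\sigma u$ are fixed rational functions of this germ. So every nonzero linear combination of the series \eqref{eq:rows} vanishes to order at most $M=D^{O(1)}$. Hence there are $N$ monomials in $q$ of degree at most $M$ whose coefficients in \eqref{eq:rows} form a matrix with determinant $\Delta\ne0$.

Each series \eqref{eq:rows} is a product of $(d+1)D$ factors, taken from a fixed finite set of series with polynomially bounded coefficients. The entries of the matrix and their conjugates are therefore at most $M^{O(D)}$ in absolute value. This gives
\begin{equation}\label{eq:upper}
 \log|\mathrm{N}_{\IQ(\zeta)/\IQ}\Delta|=O(ND\log D).
\end{equation}

{\em Step 2. Approximation of $\sigma$.}
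The map
\[ F\mapsto(1+t)^{\theta_1}F=\sum_{j\ge0}t^j\binom{\theta_1}{j}F \]
is a ring homomorphism $\km\to\km[[t]]$. It sends $\kr$ into $\kr[[t]]$, and hence $\kr_{(p)}$ into $\kr_{(p)}[[t]]$.

For $k\ge1$ put $S_k=(\IZ[\zeta]/\lambda^k)((q_1))\cdots((q_n))$. A power series which is nonzero modulo $\lambda$ is a unit in $S_k$, so $\kr_{(p)}$ and $\sigma\kr_{(p)}$ map to $S_k$. In this ring we have
\begin{equation}\label{eq:mahler}
 \sigma F=\sum_{j<k}\lambda^j\binom{\theta_1}{j}F\qquad\text{for }F\in\kr_{(p)} .
\end{equation}
Indeed, both sides are ring homomorphisms, and they agree on $\kr$ by the binomial theorem.

{\em Step 3. Divisibility.}
Put $e=(d+1)D+ck$. The module $\Lambda=V_e\cap\kr_{(p)}$ is free of rank $\rho=\dim V_e$ over $\IZ_{(p)}$. To see this, multiply by $b^e$ and note that finitely many Taylor coefficients embed $b^e\Lambda$ in a free module of finite rank.

For $j<k$, the functions $u_1^{e_1}\cdots u_d^{e_d}\binom{\theta_1}{j}(u^{e_0})$ lie in $\Lambda$. By \eqref{eq:mahler}, the images in $S_k$ of all the series \eqref{eq:rows} lie in a $\IZ[\zeta]$-module with $\rho$ generators. So our matrix is congruent modulo $\lambda^k$ to an integral matrix of rank at most $\rho$.

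Take $k=\lfloor\varepsilon D^{1+1/d}\rfloor$ with $\varepsilon>0$ small and fixed. Then $\rho\le N/2$ for large $D$, and $\lambda^{k(N-\rho)}$ divides $\Delta$. Hence
\[ \log|\mathrm{N}_{\IQ(\zeta)/\IQ}\Delta|\ge\tfrac12kN\log p . \]
For large $D$ this contradicts \eqref{eq:upper}.
\end{proof}

\section{Modular equations}

Fix $r\in\IQ^n$. Let $W\subset P\times P$ be the Zariski closure of the set of points $(s(\tau),s(\tau+r))$. Both projections $\pr_1,\pr_2:W\to P$ are dominant, and
\begin{equation}\label{eq:shift}
 \tau\circ\pr_2=\tau\circ\pr_1+r .
\end{equation}
The field $L=\IC(W)$ consists of meromorphic functions on $U$. It is stable under the $\partial_j$, with field of constants $\IC$.

Put
\[ \fh=\{\xi\in\fg\mid \xi\tau_1=\dots=\xi\tau_n=0\}, \]
and let $\fj$ be the largest ideal of $\fg$ contained in $\fh$. Since $\fg$ is semisimple, $\fg=\fg_1\oplus\fj$ for an ideal $\fg_1$. Let $G_1$ and $J$ be the corresponding connected subgroups, and let $\omega_1$ be the $\fg_1$-component of $\omega$. The functions $\tau_j$ on $P$ are $J$-invariant.

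\subsection{Comparison of the connection forms}

\begin{prop}\label{prop:alpha}
There is an automorphism $\alpha$ of the Lie algebra $\fg_1$ with $\pr_2^*\omega_1=\alpha\circ\pr_1^*\omega_1$.
\end{prop}

\begin{proof}
Let $I$ be the complex vector space of rational one-forms on $W$ whose Lie derivatives along all $\partial_j$ vanish. Elements of $I$ which are independent over $\IC$ are independent over $L$. Indeed, differentiating a shortest relation, normalized to have one coefficient equal to $1$, shows that its coefficients are constant. By \eqref{eq:MC}, the forms $\pr_1^*\omega$ and $\pr_2^*\omega$ define two injections $\iota_1,\iota_2:\fg^*\to I$.

Consider $E=K(\tau)\subset\IC(P)$. This field is also generated by $f$, $\tau$ and the derivatives of $\tau$ with respect to $f_1,\dots,f_n$. So $\fh$ annihilates $E$, and by the Galois correspondence $E$ has transcendence degree $n+\dim\fg/\fh$. The forms
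\[ d\varphi-\sum_j(\partial_j\varphi)\,d\tau_j,\qquad\varphi\in E, \]
vanish on $\fh$ and on the $\partial_j$, and span a space of dimension $\dim\fg/\fh$. Hence they span the same space as the forms $\ell(\omega)$ with $\ell\in\fh^\perp$.

After pull-back to $W$, this span depends only on the algebraic closure of the pull-back of $E$. By Theorem \ref{thm:twist}, the fields $\pr_1^*E$ and $\pr_2^*E$ have the same algebraic closure. So $\iota_1(\fh^\perp)$ and $\iota_2(\fh^\perp)$ have the same $L$-span, and are therefore equal.

For a subspace $B\subset\fg^*$, let $B^+$ be the smallest subspace containing $B$ with $dB\subset\bigwedge^2B^+$. Here $d$ is the dual of the bracket, as in \eqref{eq:MC}. Since $\bigwedge^2I$ injects into the two-forms on $W$, the equality $\iota_1(B)=\iota_2(B)$ implies $\iota_1(B^+)=\iota_2(B^+)$.

We have $B=B^+$ exactly when $B^\perp$ is an ideal. So iteration, starting from $\fh^\perp$, ends at $\fj^\perp=\fg_1^*$. Thus $\iota_1(\fg_1^*)=\iota_2(\fg_1^*)$, which defines a linear automorphism $\alpha$. It preserves the bracket by \eqref{eq:MC}.
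\end{proof}

\subsection{Removing the derivatives}

\begin{thm}\label{thm:modeq}
For every $\varphi\in\IC(X)$, the function $\varphi(\tau+r)$ is algebraic over $\IC(X)$.
\end{thm}

\begin{proof}
Let $x_1,x_2:W\to X$ be induced by $\pr_1,\pr_2$. Suppose that $x_2$ is not algebraic over $x_1$. Then through every point $w_0$ of a dense Zariski open set $W_0\subset W$ there is an irreducible algebraic curve $S$, smooth at $w_0$, on which $x_1$ is constant and $x_2$ is not. We can take $S$ to be a component of a linear section of $W$, so its degree is bounded.

{\em Step 1. Algebraic curves in $U$.}
Let $w_0=(s(a),s(a+r))\in W_0$. For $w\in S$ near $w_0$ write
\[ \pr_1(w)=g\cdot s(a),\qquad \pr_2(w)=g'\cdot s(t), \]
with $g,g'\in G^\circ$ near $1$ and $t\in U$ near $a+r$. Then $g$ is an algebraic function on $S$. So is its local component $g_1$ in $G_1$.

Let $g_1'$ be the component of $g'$ in $G_1$. By Proposition \ref{prop:alpha}, it is the image of $g_1$ under the local automorphism which integrates $\alpha$. This automorphism is algebraic, because the graph of $\alpha$ is a semisimple, hence algebraic, subalgebra of $\fg_1\oplus\fg_1$. As $\tau$ is $J$-invariant,
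\[ t=\tau\big(g'^{-1}\pr_2(w)\big)=\tau\big(g_1'^{-1}\pr_2(w)\big) \]
is an algebraic function on $S$. So is $x(t)=x_2(w)$, which is not constant. The degrees of all the equations used here are bounded independently of $w_0$.

We have found a germ of an algebraic curve in $U$ through $a+r$, on which
\begin{equation}\label{eq:Q}
 Q_j\big(t_j,z_j(t)\big)=0,\qquad j=1,\dots,n,
\end{equation}
for nonzero polynomials $Q_j$ of bounded degree. Assume that $U$ contains the closed unit polydisc around $a+r$. An affine algebraic curve is unbounded. So, by analytic continuation on its normalization, \eqref{eq:Q} holds along a path from $a+r$ to the boundary of this polydisc.

{\em Step 2. The limit at $o$.}
The condition $w_0\in W_0$ excludes only a proper analytic set of points $a$. Choose a sequence of admissible points with all $\operatorname{Im}a_j\to\infty$. Since $z_j/q_j$ is a unit at $o$,
\[ z_j(a+r+v)/z_j(a+r)\longrightarrow e^{2\pi iv_j} \]
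uniformly for $v$ in the closed unit polydisc.

After passing to a subsequence, all the paths of Step 1 end at $|v_j|=1$ for the same $j$. Normalize the polynomials $Q_j(a_j+r_j+\xi,\,z_j(a+r)\eta)$ in $\xi,\eta$ so that their largest coefficient has absolute value $1$. A subsequence converges to a polynomial $Q\ne0$. The entire function $Q(\xi,e^{2\pi i\xi})$ then has a zero on every circle $|\xi|=\rho$ with $\rho\le1$. So it vanishes identically, which contradicts the transcendence of the exponential function.
\end{proof}

\subsection{The action of monodromy on the flat coordinates}

\begin{thm}\label{thm:birational}
The subfield $\IC(\tau)$ of $\IC(P)$ is stable under $G^\circ$.
\end{thm}

\begin{proof}
Extend $\xi\in\fg_1$ from $\pr_1^*\IC(P)$ to a derivation $\tilde\xi$ of $L$. It annihilates $x_1$, and hence $x_2$ by Theorem \ref{thm:modeq}. So it is vertical for the second projection as well. By Proposition \ref{prop:alpha}, it acts there as $\alpha(\xi)$ modulo $\fj$. Applying $\tilde\xi$ to \eqref{eq:shift} gives
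\[ (\alpha(\xi)\tau_j)\circ\pr_2=(\xi\tau_j)\circ\pr_1 . \]

Let $V$ be the span of the functions $\xi\tau_j$, for $\xi\in\fg$ and $1\le j\le n$. It is a finite dimensional space of holomorphic functions on $U$, and we have just seen that it is stable under all rational translations. By continuity it is stable under real translations, and hence under the $\partial_j$. So it has a basis of functions $h(\tau)e^{m\cdot\tau}$, with $h$ a polynomial and $m\in\IC^n$.

For such a basis element, $\varphi=e^{m\cdot\tau}$ belongs to $\IC(P)$. The rational form
\[ \eta=d\varphi/\varphi-d(m\cdot\tau) \]
on $P$ is closed and vanishes on the $\partial_j$. Its Lie derivatives along the $\partial_j$ are therefore zero, and $\eta=\ell(\omega)$ with a constant $\ell\in\fg^*$. Closedness means that $\ell$ vanishes on $[\fg,\fg]=\fg$, so $\eta=0$. The logarithmic differential of a nonconstant rational function is never the differential of a rational function. Hence $m=0$, and $V\subset\IC[\tau]$.

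It follows that the $\IC(P)$-span of $d\tau_1,\dots,d\tau_n$ is stable under $\fg$, and so under $G^\circ$. Thus $G^\circ$ preserves the algebraic closure of $\IC(\tau)$ in $\IC(P)$. This closure is $\IC(\tau)$ itself, because $\IC(P)\subset\kk(\tau)$ and the $\tau_j$ are algebraically independent over the field $\kk$ of periodic functions.
\end{proof}

The monodromy group of the finite \'etale cover $X_1=G^\circ\backslash P$ of $X$ lies in $G^\circ$. This completes the proof of Theorem \ref{Secondthm}.

\begin{cor}\label{cor:hodge}
Suppose that the mirror system comes from a polarized integral variation of Hodge structures of weight $m$ with $h^{m,0}=1$, the periods being those of a generator of $H^{m,0}$. Suppose that $\fg$ is simple and that there is a moderate mirror map. Then the orbit $\mathcal D$ of $G^\circ(\IR)^+$ containing the period image is a Hermitian symmetric domain of dimension $n$. The period map from $X_1$ to the corresponding arithmetic quotient of $\mathcal D$ is dominant.
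\end{cor}

\begin{proof}
By the theorem of the fixed part \cite{Deligne71,Andre}, the period image lies in a single orbit $\mathcal D$, which is open in a flag variety $\check{\mathcal D}$ of $G^\circ$. At a general point of the image, let $\fg=\bigoplus\fg^k$ be the Hodge grading. The stabilizer of this point has the parabolic Lie algebra $\mathfrak p=\fg^{\ge0}$.

The $\tau_j$ depend only on the line $H^{m,0}$, so they are rational functions on $\check{\mathcal D}$. By Theorem \ref{thm:birational}, their fibers form an invariant foliation of codimension $n$. It corresponds to a subalgebra $\mathfrak q\supset\mathfrak p$ of codimension $n$, which is graded because $\mathfrak p$ contains the grading element.

The period map is horizontal and the $\tau_j$ are local coordinates on $X$. Hence $\fg=\mathfrak q+\fg^{-1}$, and so $\mathfrak q\supset\fg^{\le-2}$. If $\fg^{\le-2}\ne0$, then $\mathfrak q$ contains a Borel subalgebra and the lowest root vector, which forces $\mathfrak q=\fg$. Thus $\fg=\fg^{-1}\oplus\fg^0\oplus\fg^1$. So $\mathcal D$ is Hermitian symmetric, $\mathfrak p$ is maximal, and $\mathfrak q=\mathfrak p$. This gives $\dim\mathcal D=n$.
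\end{proof}

\section{Mirror maps and symmetric domains}

In this section we assume the hypotheses of Theorem \ref{Mainthm}. The tube $T$ is biholomorphic to a bounded domain. By H.~Cartan's theorem, $\Aut(T)$ is a Lie group acting properly on $T$. The subgroup $\Gamma$ is discrete, because $f$ is locally injective at a general point.

\subsection{The monodromy group preserves the tube}

\begin{lem}\label{lem:boundary}
Let $Z$ be a connected complex manifold of dimension $n$. Let $t$ and $\varphi$ be $n$-tuples of meromorphic functions on $Z$, with $t$ generically of rank $n$. Suppose that, on some nonempty open set, $t$ takes values in $T$ and $f\circ t=\varphi$. Then $t$ is a holomorphic map $Z\to T$, and $f\circ t=\varphi$.
\end{lem}

\begin{proof}
Let $Z'$ be the connected dense open set on which $t$ and $\varphi$ are holomorphic and $t$ has rank $n$. Consider the points $y\in Z'$ such that $t(y)\in T$ and $f\circ t=\varphi$ near $y$. They form a nonempty open set.

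Let $y\in Z'$ be a limit of such points, and let $\psi$ be a local inverse of $t$ on a ball $B$ around $t(y)$. Then $\varphi\circ\psi$ agrees with $f$ on an open subset of the convex set $B\cap T$, and hence on all of it. Since $f$ extends across no boundary point, $t(y)\in T$. So our set is also closed, and equals $Z'$.

Let $\ell$ be a real linear form which is positive on $C$. Then $\ell\circ t$ maps $Z'$ to the upper half plane. By Riemann's extension theorem and the maximum principle, it extends to a holomorphic map from $Z$ to the upper half plane. Such forms $\ell$ span the dual space and cut out $C$, and the lemma follows.
\end{proof}

Let $\tilde X$ be the universal cover of $X_1$. By the lemma, $\tau$ continues to a holomorphic map $\tau:\tilde X\to T$.

\begin{prop}\label{prop:onto}
For every $\delta\in\pi_1(X_1)$ there is $g_\delta\in\Gamma$ with $\tau\circ\delta=g_\delta\circ\tau$. The complement of $\tau(\tilde X)$ in $T$ has measure zero.
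\end{prop}

\begin{proof}
By Theorem \ref{thm:birational}, $\tau\circ\delta=g_\delta\circ\tau$ for a birational map $g_\delta$ of $\IC^n$. On an open subset of $T$ it takes values in $T$ and satisfies $f\circ g_\delta=f$. Lemma \ref{lem:boundary}, applied with $Z=T$ to $g_\delta$ and to its inverse, shows that $g_\delta\in\Gamma$.

Choose a dense Zariski open set $V\subset\IC^n$ over which $f$ restricts to a finite \'etale covering by an open subset of $X_1$. Let $T'\subset T$ be the set where $f$ is holomorphic with values in $V$. It is connected and its complement has measure zero. The map $f:T'\to V$ lifts to a map from the universal cover of $T'$ to $\tilde X$. We can choose the lift to be a local inverse of $\tau$ near one point. By the identity theorem it is so everywhere, and $T'\subset\tau(\tilde X)$.
\end{proof}

\subsection{Finite volume}

\begin{prop}\label{prop:lattice}
The group $\Aut(T)$ is unimodular, and $\Gamma$ is a lattice in it.
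\end{prop}

\begin{proof}
We use the Kobayashi--Eisenman measure $\mu$ \cite[Ch.~7]{Kobayashi}. It does not increase under holomorphic maps and is compatible with coverings. On a bounded domain it is locally comparable to Lebesgue measure.

The measure of $X_1$ is finite. Indeed, a normal crossing compactification covers $X_1$, up to a null set, by finitely many sets $(\Delta^*_{1/2})^n$, each contained in a chart $(\Delta^*)^n\subset X_1$. These sets have finite Poincar\'e volume.

Let $\Phi\subset T$ be the image under $\tau$ of a fundamental domain for $\pi_1(X_1)$. Then $\mu(\Phi)<\infty$. By Proposition \ref{prop:onto}, the $\Gamma$-translates of $\Phi$ cover almost all of $T$.

Let $dg$ be a left Haar measure on $\Aut(T)$, and let $\mathcal F$ be a Borel fundamental domain for the left action of $\Gamma$. For a closed ball $B\subset T$,
\begin{align*}
 \operatorname{vol}(\mathcal F)\,\mu(B)
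 &\le\int_{\mathcal F}\sum_{\delta\in\Gamma}\mu(\delta gB\cap\Phi)\,dg
 =\int_\Phi\operatorname{vol}\{g\mid\tau\in gB\}\,d\mu(\tau)\\
 &\le\mu(\Phi)\cdot\operatorname{vol}\{g\mid gB\cap B\ne\emptyset\}.
\end{align*}
The last factor is finite because the action is proper. So $\mathcal F$ has finite volume. Every right translate of $\mathcal F$ is again a fundamental domain, and hence has the same volume. Thus the modular function is trivial.
\end{proof}

\subsection{Symmetry and arithmeticity}

\begin{thm}\label{thm:symmetric}
The tube $T$ is a Hermitian symmetric domain.
\end{thm}

\begin{proof}
By Kaup, Matsushima and Ochiai \cite{KMO}, the Lie algebra of $\Aut(T)$ is
\[ \fa=\fa_{-1}\oplus\fa_0\oplus\fa_1 . \]
Here $\fa_k$ consists of homogeneous polynomial vector fields of degree $k+1$, and $\fa_{-1}=\IR^n$ consists of the real translations. The Euler field $\epsilon=\sum\tau_j\partial_j$ lies in $\fa_0$ and acts on $\fa_k$ by $k$. Unimodularity gives $\operatorname{tr}\operatorname{ad}\epsilon=0$, that is, $\dim\fa_1=n$.

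Write $a\in\fa_1$ as $a(\tau,\tau)\cdot\partial$, with $a$ symmetric and bilinear. Its coefficients are real, since double brackets with real translations lie in $\fa_{-1}$.

Fix $y\in C$. If $a(y,y)=0$, then the flow of $a$ fixes $iy$ and lies in a compact group, so $\operatorname{ad}a$ is semisimple. It is also nilpotent by the grading. Hence it is zero, and $a=[\epsilon,a]=0$. So $a\mapsto a(y,y)$ is injective, and therefore a bijection $\fa_1\to\IR^n$.

The field $[y\cdot\partial,a]\in\fa_0$ has the value $2i\,a(y,y)$ at $iy$. Together with the translations, these values span the real tangent space. So every orbit of $\Aut(T)^\circ$ is open, and this group is transitive. By Hano's theorem \cite{Hano}, a bounded domain with a transitive connected unimodular group of automorphisms is symmetric.
\end{proof}

\begin{thm}\label{thm:arithmetic}
The lattice $\Gamma$ is arithmetic.
\end{thm}

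\begin{proof}
Let $r\in\IQ^n$. By Theorem \ref{thm:modeq}, each $f_j(\tau+r)$ is a root of a polynomial with $\Gamma$-invariant coefficients. So a subgroup of finite index in $\Gamma$ fixes $f(\tau+r)$. The same holds for $-r$. Hence translation by $r$ commensurates $\Gamma$.

By Theorem \ref{thm:symmetric}, $H=\Aut(T)^\circ$ has finite index in $\Aut(T)$, and is semisimple with trivial center and no compact factors. There is a decomposition $H=\prod H_k$ such that $\Gamma$ is commensurable with a product of irreducible lattices $\Gamma_k\subset H_k$.

The translation group $\IR^n$ projects nontrivially to each $H_k$, because its vector fields span the tangent spaces of $T$ over $\IC$. The image of $\IQ^n$ in $H_k$ is therefore not discrete, and it commensurates $\Gamma_k$. By Margulis' theorem \cite[Ch.~IX]{Margulis}, an irreducible lattice of infinite index in its commensurator is arithmetic. So every $\Gamma_k$ is arithmetic, and so is $\Gamma$.
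\end{proof}

This concludes the proof of Theorem \ref{Mainthm}.

\begin{rem}
Integrality cannot be dropped from Theorem \ref{Mainthm}. Replace the angles $(0,\pi/2,\pi/4)$ of the quartic by $(0,\pi/2,\pi/5)$. The inverse triangle function is still a quotient of $q$-series of polynomial growth, with the real axis as natural boundary. But its group is not arithmetic.

The growth condition cannot be dropped from Theorem \ref{Secondthm} or Corollary \ref{cor:hodge}. The mirror map of the quintic threefold has integer coefficients \cite{KR}, while its monodromy is Zariski dense in $Sp_4$ and its period domain is not Hermitian. More generally, Corollary \ref{cor:hodge} shows that a mirror system of Calabi--Yau threefolds with Zariski dense monodromy in $Sp_{2n+2}$ has no moderate mirror map, whatever rational functions on the base are used.

The hypothesis on $\partial T$ was used only in Lemma \ref{lem:boundary}. We have not proved that every moderate mirror map has such a tube as its natural domain. If that is true, Theorem \ref{Mainthm} applies to all moderate mirror maps.
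\end{rem}

\end{document}
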